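\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{definition}
\newtheorem{xpl}{Example}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\IO}{I\Omega}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}

\title{Symplectic Singularities, Contact Structures,\\ and Intersection Cohomology}
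\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a {\em symplectic variety}: a normal complex variety whose smooth
locus carries a holomorphic symplectic form that extends to a resolution. We
show that the local intersection cohomology of $X$ vanishes in odd degrees, and
is pure of type $(p,p)$ in degree $2p$. We also show that the symplectic form
satisfies a hard Lefschetz theorem for intersection cohomology. No further
hypothesis is placed on the singularities. It follows that the intersection
cohomology of a singular Fano contact variety is entirely of type $(p,p)$, and
that the intersection cohomology of every primitive symplectic variety has
Looijenga--Lunts--Verbitsky algebra $\so(4,b_2-2)$.
\end{abstract}

\section{Introduction}

Which of the topological restrictions imposed by quaternionic holonomy survive
when the underlying space is allowed to be singular? For manifolds, two such
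restrictions are classical. The first is Salamon's theorem \cite{sal} that a
compact quaternion-K\"ahler manifold of positive scalar curvature has no
rational cohomology in odd degrees. This is really a fact about its twistor
space, which is a Fano contact manifold, and whose cohomology is therefore all
of type $(p,p)$. The second concerns irreducible compact hyper-K\"ahler
manifolds. Here the holomorphic symplectic form obeys a hard Lefschetz theorem
\cite{fuj}, and the Lefschetz operators of all classes of degree $2$ fit
together into an action of $\so(4,b_2-2)$ on cohomology \cite{ll,ver}.

Holomorphic symplectic geometry underlies the first situation as well as the
second. The cone over a Fano contact manifold $Z$ is symplectic, and LeBrun
\cite{leb} showed that it is hyper-K\"ahler when $Z$ is K\"ahler-Einstein. He
concluded that $Z$ is then a twistor space, and suggested that the metric
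hypothesis might be unnecessary. This has recently been confirmed, together with
the LeBrun--Salamon conjecture \cite{ls}: every Fano contact manifold is
homogeneous \cite{oai,hlw,hlw2,fu}. What remains to be understood is the
singular theory, whose natural setting is due to Beauville \cite{bea}.

\begin{defn}
A {\em symplectic variety} is a normal variety $X$, together with a closed
non-degenerate regular $2$-form $\sigma$ on $X_{\reg}$ which extends to a
regular $2$-form on one, and hence every, resolution of singularities.
\end{defn}

Every germ of such a variety is now known to be a singular hyper-K\"ahler cone;
see \cite{oda} and the work of Namikawa--Odaka and Xu--Zhuang described there.
These spaces are very numerous, and we will not classify them. Our purpose is to
show that both of the above restrictions hold for all of them, once cohomology
is replaced by intersection cohomology. We write $IH^k_x(X)$ for the rational
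intersection cohomology of a small neighborhood of a point $x\in X$.

\begin{main}\label{local}
Let $x$ be any point of a symplectic variety $X$. Then $IH^k_x(X)=0$ for all odd
$k$, and the mixed Hodge structure on $IH^{2p}_x(X)$ is pure of type $(p,p)$ for
all $p$.
\end{main}

Kaledin \cite{kal,kal2} proved this when $X$ has a symplectic resolution, which
a singular terminal $X$ never does. For the cone over a smooth $3$-Sasakian
manifold, the vanishing is a theorem of Galicki and Salamon \cite{gs}. For
nilpotent orbit closures and for slices in affine Grassmannians, it is the
parity vanishing familiar from representation theory \cite{lus,kl}. Theorem
\ref{local} shows that the symplectic form alone accounts for all of these. It
also gives the singular form of Salamon's theorem; the relevant definition is
recalled in Example \ref{cone}.

\begin{maincor}\label{contact}
Let $Z$ be a Fano contact variety, possibly singular. Then $IH^k(Z)=0$ for all
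odd $k$, and $IH^{2p}(Z)$ is of type $(p,p)$ for all $p$.
\end{maincor}

Saito's theory of Hodge modules \cite{sai,sai2} attaches to $X$ certain
complexes $\IO^p_X$ of coherent sheaves, which are to intersection cohomology
what the sheaves $\Omega^p$ are to the cohomology of a manifold. We will prove
Theorem \ref{local} hand in hand with the following statement about them.

\begin{main}\label{lef}
Let $(X,\sigma)$ be a symplectic variety of dimension $2n$. For $0\le p\le n$,
multiplication by $\sigma^{n-p}$ induces an isomorphism
$\IO^p_X\to\IO^{2n-p}_X$ in the derived category. If $X$ is projective, it
therefore induces isomorphisms $IH^{p,q}(X)\to IH^{2n-p,q}(X)$ for all $q$.
\end{main}

The problem of proving such a theorem is taken from the work of Tighe
\cite{tig}, who established the statement about $IH^{p,q}$ for primitive
symplectic varieties with isolated singularities. {\em Primitive} symplectic
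varieties (Definition \ref{prim}) are the singular counterparts of irreducible
hyper-K\"ahler manifolds, and Tighe used his result to extend the theorem of
Looijenga--Lunts and Verbitsky to the case of isolated singularities. With
Theorem \ref{lef}, that restriction disappears.

\begin{main}\label{llv}
Let $X$ be a primitive symplectic variety. Then the Lefschetz
$\mathfrak{sl}_2$-triples of classes in $H^2(X,\R)$ generate a Lie algebra of
endomorphisms of $IH^*(X,\R)$ isomorphic to $\so(4,b_2(X)-2)$.
\end{main}

There are several further consequences. On a symplectic cone, every perverse
sheaf which is constructible along the symplectic leaves is semisimple
(Corollary \ref{semi}). The odd intersection Betti numbers of a primitive
symplectic variety are divisible by $4$ (Corollary \ref{four}). Finally, the
Shen--Yin identity between perverse numbers and Hodge numbers holds for
Lagrangian fibrations of all projective primitive symplectic varieties
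(Corollary \ref{pw}).

The idea of playing a vanishing theorem of Nakano type against the isomorphism
$\Omega^p\cong\Omega^{2n-p}$ goes back to Salamon, and was used by Kaledin for
resolutions. The difficulty here is that the corresponding isomorphism for
$\IO^p_X$ is one of the things to be proved. We resolve this by an induction on
dimension, which is carried by the estimate
\[
\codim\Supp\cH^q(\IO^p_X)\ \ge\ 2q+2\qquad (q>0).
\]
The argument needs neither a metric nor a $\C^\times$-action, and does not use
the recent results on contact manifolds and hyper-K\"ahler cones quoted above.

\bigskip

\noindent{\bf Notation.} Varieties are irreducible and defined over $\C$. They
are algebraic, except that compact K\"ahler spaces are allowed in
\S\ref{cpt}. The intersection complex $\IC_X$ of a $d$-dimensional variety is
normalized to be perverse, so that $IH^k(X)=H^{k-d}(X,\IC_X)$ and
$IH^k_x(X)=\cH^{k-d}(\IC_X)_x$. Hodge filtrations are indexed so as to be
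decreasing. The letter $x$ denotes a closed point, while $\eta$ may be any point
of the scheme $X$. The empty set has infinite codimension.

\section{Symplectic Varieties}

We begin with the examples that link the subject to contact geometry.

\begin{xpl}\label{cone}
Following \'Smiech \cite{smi}, a {\em Fano contact variety} is a projective
variety $Z$ of dimension $2n-1$ with rational singularities, equipped with an
ample line bundle $L$ and an $L$-valued $1$-form $\theta$ on $Z_{\reg}$ such
that $\theta\wedge(d\theta)^{n-1}$ has no zeros. Consider the normal affine cone
\[
Y=\Spec\bigoplus_{k\ge0}H^0(Z,L^k),
\]
with vertex $o$. Then $Y-o$ is the complement of the zero section in $L^*$. Over
$Z_{\reg}$, the form $\theta$ lifts to an ordinary $1$-form $\hat\theta$ on this
space, and $\sigma=d\hat\theta$ is symplectic \cite[\S2]{leb}. If
$\nu:\tilde Z\to Z$ is a resolution, then $\theta$ extends to a section of
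$\Omega^1_{\tilde Z}\otimes\nu^*L$, because forms on the smooth locus of a
variety with rational singularities extend to any resolution \cite{ks}. Hence
$\hat\theta$ and $\sigma$ are regular on the total space of $\nu^*L^*$, which is
a resolution of $Y$. Thus $Y$ is a symplectic variety.
\end{xpl}

\begin{xpl}
Normalized closures of nilpotent orbits are symplectic varieties, as are
quotients of symplectic varieties by finite groups preserving $\sigma$
\cite{bea}. So are all Coulomb branches in the sense of Braverman, Finkelberg
and Nakajima \cite{bel}.
\end{xpl}

Since $X$ is normal, the Poisson bracket defined by $\sigma$ on $X_{\reg}$
extends to a bracket $\{\cdot,\cdot\}$ on $\cO_X$. Its structure is described in
\cite{kal}.

\begin{thm}[Kaledin]\label{leaves}
A symplectic variety is a finite disjoint union of smooth, connected, locally
closed Poisson subvarieties, called its {\em leaves}, on each of which the
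Poisson structure is non-degenerate. The closure of a leaf is a union of leaves,
and its normalization is a symplectic variety.
\end{thm}

In particular, there are only finitely many points at which all Poisson brackets
vanish. Near any other point, the dimension can be reduced by the usual
splitting argument of Poisson geometry.

\begin{prop}\label{split}
Let $X$ be a symplectic variety of dimension $2n$, and suppose that
$\{f_1,f_2\}(x)\ne0$ for some $f_1,f_2\in\cO_{X,x}$. Then there is a symplectic
variety $S$ of dimension $2n-2$ such that the analytic germ $(X,x)$ is
isomorphic to a germ of $S\times\C^2$.
\end{prop}

\begin{proof}
We may assume that $X$ is affine, that $f_1$ and $f_2$ are regular on $X$ and
vanish at $x$, and that $u=\{f_1,f_2\}$ is invertible. Let $S$ be the subscheme
$f_1=f_2=0$. The derivations
\[
v_1=-u^{-1}\{f_2,\cdot\},\qquad v_2=u^{-1}\{f_1,\cdot\}
\]
satisfy $v_i(f_j)=\delta_{ij}$. They have local holomorphic flows, since they
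lift to vector fields on an ambient affine space which preserve the ideal of
$X$. Near any point of $S$, the map
\[
S\times\C^2\to X,\qquad (s,t_1,t_2)\mapsto\exp(t_1v_1)\exp(t_2v_2)s
\]
is an isomorphism of analytic germs, with inverse
\[
y\mapsto\big(\exp(-f_2(y)v_2)\exp(-f_1(y)v_1)y,\ f_1(y),\ f_2(y)\big).
\]
Thus $S$ is reduced and normal, and $S_{\reg}=S\cap X_{\reg}$. After shrinking
$X$, we may also assume that $S$ is irreducible.

Along $S_{\reg}$, the tangent space of $S$ is the $\sigma$-orthogonal complement
of the symplectic plane spanned by $v_1$ and $v_2$. Hence $\sigma$ restricts to
a symplectic form on $S_{\reg}$. Finally, let $\tilde X\to X$ be a resolution
which is an isomorphism over $X_{\reg}$. A resolution of the strict transform of
$S$ in $\tilde X$ is a resolution of $S$, and the extension of $\sigma$ to
$\tilde X$ pulls back to a regular form on it.
\end{proof}

We next collect what we need from Hodge theory. Let $X$ be any normal variety of
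dimension $d>0$. Then $\IC_X$ underlies a pure Hodge module of weight $d$. In
terms of a local embedding of $X$ in a manifold, this is a filtered
$\mathcal D$-module, and so has a filtered de Rham complex $\DR(\IC_X)$, placed
in non-positive degrees. The complexes
\[
\IO^p_X=\gr_F^p\DR(\IC_X)[p-d]
\]
are well defined in the bounded derived category of coherent sheaves on $X$, and
$\IO^p_X$ restricts to $\Omega^p$ on $X_{\reg}$. The following facts are
contained in \cite{sai,sai2}; a convenient account of the graded de Rham complex
is given in \cite{ks}.

\begin{thm}[Saito]\label{saito}
Let $X$ be a normal variety of dimension $d>0$, and let $\pi:\tilde X\to X$ be a
projective resolution which is an isomorphism over $X_{\reg}$.
\begin{description}
\item[(i)] The Hodge module $\IC_X$ is a direct summand of
$R\pi_*\Q_{\tilde X}[d]$. The inclusion and projection induce morphisms
\[
\IO^p_X\longrightarrow R\pi_*\Omega^p_{\tilde X}\longrightarrow\IO^p_X
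\]
whose composition is the identity, and which are the identity over $X_{\reg}$.
In particular, $\IO^p_X=0$ unless $0\le p\le d$.
\item[(ii)] $\cH^q(\IO^p_X)=0$ whenever $q<0$ or $p+q>d$.
\item[(iii)] If $\omega_X^\bullet$ is the dualizing complex, then
$R\mathcal Hom(\IO^p_X,\omega_X^\bullet)\cong\IO^{d-p}_X[d]$.
\item[(iv)] The analytification of $\IO^p_X$ near $x$ depends only on the
analytic germ $(X,x)$. If $\varpi:X\times\C\to X$ is the projection, then
$\IO^p_{X\times\C}\cong\varpi^*\IO^p_X\oplus\varpi^*\IO^{p-1}_X$.
\item[(v)] The group $IH^k_x(X)$ carries a mixed Hodge structure with weights
$\le k$, and vanishes for $k\ge d$.
\item[(vi)] If $X$ is projective, then $IH^k(X)$ is a pure Hodge structure of
weight $k$, and $IH^{p,q}(X)\cong H^q(X,\IO^p_X)$, compatibly with the morphisms
of {\rm(i)}.
\end{description}
\end{thm}

We will use two formal consequences. First, let $\eta\in X$ be a point of
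codimension $c$, and write $H^q_\eta$ for local cohomology over the ring
$\cO_{X,\eta}$. By (iii) and Grothendieck's local duality theorem,
\begin{equation}\label{dual}
H^q_\eta(\IO^p_X)\ \mbox{ is the Matlis dual of }\ \cH^{c-q}(\IO^{d-p}_X)_\eta .
\end{equation}

Second, let $K_x$ be the stalk at $x$ of the analytic de Rham complex
$\DR(\IC_X)[-d]$, so that $H^k(K_x)=IH^k_x(X)\otimes\C$. The filtration
$F^\bullet K_x$ is exhaustive, and $F^pK_x=0$ for $p\gg0$. By (i), its graded
pieces are acyclic unless $0\le p\le d$. Thus $F^0K_x\to K_x$ is a
quasi-isomorphism, and there is a convergent spectral sequence
\begin{equation}\label{ss}
E_1^{p,q}=\cH^q(\IO^p_X)_x\otimes_{\cO_{X,x}}\cO^{an}_{X,x}
\ \Longrightarrow\ IH^{p+q}_x(X)\otimes\C .
\end{equation}
By faithful flatness, $E_1^{p,q}=0$ iff $\cH^q(\IO^p_X)_x=0$.

Theorem \ref{local} can now be reduced to a statement about coherent sheaves.

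\begin{prop}\label{tate}
Let $x$ be a point of a normal variety $X$, and suppose that
$\cH^q(\IO^p_X)_x=0$ whenever $q>p$. Then $IH^k_x(X)$ vanishes for odd $k$, and
is pure of type $(k/2,k/2)$ for even $k$.
\end{prop}

\begin{proof}
Put $m=\lceil k/2\rceil$. For $p<m$ we have $k-p>p$, and hence
$H^k(\gr^p_FK_x)=0$. It follows that $H^k(F^mK_x)\to H^k(K_x)$ is surjective.

Let $i$ denote the inclusion of $x$. The mixed Hodge structure on $IH^k_x(X)$ is
that of $H^{k-d}(i^*\IC_X)$. The adjunction map $\IC_X\to i_*i^*\IC_X$ is a
morphism in the derived category of mixed Hodge modules, and so induces a
morphism of de Rham complexes in the filtered derived category. On stalk
cohomology at $x$ it is the identity. The image of $H^k(F^mK_x)$ is therefore
contained in the Hodge filtration $F^m$ of $IH^k_x(X)\otimes\C$, and so this
$F^m$ is the whole space.

Consequently every non-zero Hodge number $h^{a,b}$ of $IH^k_x(X)$ has
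$a\ge k/2$. By Hodge symmetry on the weight-graded pieces, it also has
$b\ge k/2$. But $a+b\le k$ by Theorem \ref{saito}(v). Hence $a=b=k/2$.
\end{proof}

\section{Symplectic Structures and Hodge Theory}

Let $(X,\sigma)$ be a symplectic variety of dimension $2n>0$. Choose a
resolution and a splitting as in Theorem \ref{saito}(i), and let $\tilde\sigma$
be the extension of $\sigma$ to $\tilde X$. For $0\le p\le n$, we define
{\em multiplication by $\sigma^{n-p}$} to be the composition
\[
\lambda_p:\ \IO^p_X\longrightarrow R\pi_*\Omega^p_{\tilde X}
\xrightarrow{\ \tilde\sigma^{n-p}\wedge\ }R\pi_*\Omega^{2n-p}_{\tilde X}
\longrightarrow\IO^{2n-p}_X .
\]
Over $X_{\reg}$, this is an isomorphism by linear algebra. We will use no other
property of $\lambda_p$ in this section, so the choices made do not matter.

Our first step says that a bound on supports forces $\lambda_p$ to be an
isomorphism everywhere. The argument is the one that proves the uniqueness of
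minimal extensions in the theory of perverse coherent sheaves, due to Deligne and
Arinkin--Bezrukavnikov \cite{ab}.

\begin{prop}\label{ext}
Let $X$ be a symplectic variety of dimension $2n$, and suppose that
\begin{equation}\label{supp}
\codim\Supp\cH^q(\IO^p_X)\ge 2q+2\qquad\mbox{for all $p$ and all $q>0$.}
\end{equation}
Then $\lambda_p$ is an isomorphism for $0\le p\le n$.
\end{prop}

\begin{proof}
Let $C$ be the cone of $\lambda_p$, and suppose that $C\ne0$. Let $\eta$ be the
generic point of a component of the support of $C$, and let $c$ be its
codimension. Since $\eta$ lies in the singular locus of a normal variety,
$c\ge2$.

If $q>c/2-1$, then $q>0$ and $2q+2>c$. Thus (\ref{supp}) gives
\[
\cH^q(\IO^r_X)_\eta=0\qquad\mbox{for all $r$ and all } q>c/2-1,
\]
and (\ref{dual}) then gives
\[
H^q_\eta(\IO^r_X)=0\qquad\mbox{for all $r$ and all } q<c/2+1 .
\]
Take $r=p$ and $r=2n-p$. The long exact sequences of the cone show that
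$\cH^q(C)_\eta=0$ for $q>c/2-1$, and that $H^q_\eta(C)=0$ for $q<c/2$. Every
integer $q$ lies in at least one of these two ranges. On the other hand, the
localization $C_\eta$ is supported at the closed point of
$\Spec\cO_{X,\eta}$, so that $H^q_\eta(C)=\cH^q(C)_\eta$ for all $q$. Hence
$C_\eta=0$, a contradiction.
\end{proof}

The second step runs in the opposite direction. If the $\lambda_p$ are
isomorphisms away from a point, we obtain a vanishing theorem at the point
itself.

\begin{prop}\label{point}
Let $X$ be a symplectic variety of dimension $2n>0$, and let $x\in X$. Suppose
that $\lambda_0,\dots,\lambda_n$ are isomorphisms over $X-x$. Then
$\cH^q(\IO^p_X)_x=0$ whenever $q>p$, and also whenever $q\ge n$.
\end{prop}

\begin{proof}
We may assume that $0\le p\le 2n$. By Theorem \ref{saito}(ii), there is nothing
to prove if $p+q>2n$.

Suppose next that $p+q<2n$. If $q\ge n$, then $p<n\le q$; so under either
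hypothesis we have $q>p$, and hence $p<n$. Let $U=\Spec\cO_{X,x}-\{x\}$, and
consider the commutative diagram
\[
\begin{array}{ccccc}
H^q_x(\IO^p_X)&\longrightarrow&\cH^q(\IO^p_X)_x&\longrightarrow&H^q(U,\IO^p_X)\\[4pt]
&&\Big\downarrow{\scriptstyle\lambda_p}&&\Big\downarrow{\scriptstyle\lambda_p}\\[6pt]
&&\cH^q(\IO^{2n-p}_X)_x&\longrightarrow&H^q(U,\IO^{2n-p}_X),
\end{array}
\]
whose top row is exact. By (\ref{dual}), its first term is dual to
$\cH^{2n-q}(\IO^{2n-p}_X)_x$. This vanishes by Theorem \ref{saito}(ii), because
$(2n-p)+(2n-q)>2n$. The right-hand vertical map is an isomorphism by hypothesis.
Thus $\cH^q(\IO^p_X)_x$ injects into the lower right-hand group. But this
injection factors through $\cH^q(\IO^{2n-p}_X)_x$, which vanishes by Theorem
\ref{saito}(ii), because $(2n-p)+q>2n$. We conclude that
\begin{equation}\label{below}
\cH^q(\IO^p_X)_x=0\qquad\mbox{if } q>p \mbox{ and } p+q<2n .
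\end{equation}

There remains the case $p+q=2n$, in which either hypothesis implies $q\ge p$.
Here we use the spectral sequence (\ref{ss}). The differentials leaving the
position $(p,q)$ land in total degree $2n+1$, where $E_1$ vanishes. Those
arriving at $(p,q)$ come from the positions $(p-r,q+r-1)$ with $r\ge1$. These
have total degree $2n-1$ and satisfy $q+r-1>p-r$, so $E_1$ vanishes there by
(\ref{below}). Hence $E_1^{p,q}=E_\infty^{p,q}$. This is a subquotient of
$IH^{2n}_x(X)\otimes\C$, which is zero by Theorem \ref{saito}(v).
\end{proof}

The two steps can now be made to feed each other.

\begin{thm}\label{van}
Every symplectic variety $X$ satisfies the estimate {\rm(\ref{supp})}. Moreover,
$\cH^q(\IO^p_X)=0$ whenever $q>p$.
\end{thm}

\begin{proof}
We argue by induction on $n=\frac12\dim X$. Both assertions are local, and both
are obvious when $X$ is smooth, in particular when $n=0$. Let $n>0$, and let
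$\Sigma\subset X$ be the set of points at which all Poisson brackets vanish. By
Theorem \ref{leaves}, $\Sigma$ is finite.

Near a point of $X-\Sigma$, Proposition \ref{split} identifies $X$ analytically
with $S\times\C^2$, where $S$ is a symplectic variety of dimension $2n-2$. By
Theorem \ref{saito}(iv), the sheaf $\cH^q(\IO^p_X)$ is then identified with the
pull-back of
\[
\cH^q(\IO^p_S)\oplus\cH^q(\IO^{p-1}_S)^{\oplus2}\oplus\cH^q(\IO^{p-2}_S).
\]
By induction, this vanishes for $q>p$, and its support has codimension at least
$2q+2$ for $q>0$. Both assertions therefore hold on $X-\Sigma$.

Proposition \ref{ext}, applied to $X-\Sigma$, now shows that every $\lambda_p$
is an isomorphism there. We may thus apply Proposition \ref{point} to each
$x\in\Sigma$, after deleting the other points of $\Sigma$. This proves that
$\cH^q(\IO^p_X)=0$ on all of $X$ when $q>p$. It also proves that $x$ can belong
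to the support of $\cH^q(\IO^p_X)$ only if $q\le n-1$, in which case
$\codim\{x\}=2n\ge2q+2$. Hence (\ref{supp}) holds on all of $X$.
\end{proof}

\setcounter{main}{2}
\begin{main}
Let $(X,\sigma)$ be a symplectic variety of dimension $2n$. For $0\le p\le n$,
multiplication by $\sigma^{n-p}$ induces an isomorphism
$\IO^p_X\to\IO^{2n-p}_X$. If $X$ is projective, it therefore induces
isomorphisms $IH^{p,q}(X)\to IH^{2n-p,q}(X)$ for all $q$.
\end{main}

\begin{proof}
The first assertion follows from Theorem \ref{van} and Proposition \ref{ext}.
The second then follows from Theorem \ref{saito}(vi).
\end{proof}

\setcounter{main}{0}
\begin{main}
Let $x$ be any point of a symplectic variety $X$. Then $IH^k_x(X)=0$ for all odd
$k$, and $IH^{2p}_x(X)$ is pure of type $(p,p)$ for all $p$.
\end{main}

\begin{proof}
Theorem \ref{van} verifies the hypothesis of Proposition \ref{tate}.
\end{proof}

\begin{rmk}
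The extension of $\sigma$ to a resolution is essential. The cone over a smooth
plane cubic is normal, and has a symplectic form on its smooth locus, but
$IH^1\neq0$ at its vertex. Nor is it enough that the singularities be mild. The
cone over a smooth cubic threefold is a terminal Gorenstein fourfold, and $IH^3$
has dimension $10$ at its vertex.
\end{rmk}

\begin{maincor}
Let $Z$ be a Fano contact variety, possibly singular. Then $IH^k(Z)=0$ for all
odd $k$, and $IH^{2p}(Z)$ is of type $(p,p)$ for all $p$.
\end{maincor}

\begin{proof}
Let $\dim Z=2n-1$, and let $Y$ be the symplectic cone of Example \ref{cone}. For
$k\le2n-1$, there are isomorphisms of mixed Hodge structures
\[
IH^k_o(Y)\cong IH^k(Y)\cong IH^k(Y-o)\cong IH^k(Z)/c_1(L)\cdot IH^{k-2}(Z).
\]
The first comes from the contracting $\C^\times$-action, the second from the
cosupport condition for $\IC_Y$, and the third from the Gysin sequence and the
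hard Lefschetz theorem for $L$. Theorem \ref{local} and induction on $k$ now
give the claim for $k\le2n-1$. Poincar\'e duality gives it in the remaining
degrees.
\end{proof}

Theorem \ref{local} also applies to the closures of the leaves, and to their
finite covers.

\begin{cor}\label{twist}
Let $S$ be a leaf of a symplectic variety, and let $\mathcal L$ be a local
system of complex vector spaces on $S$ with finite monodromy. Then
$\cH^j(\IC(\bar S,\mathcal L))=0$ for all odd $j$.
\end{cor}

\begin{proof}
We may assume that $\mathcal L$ is irreducible. Let $S'\to S$ be a connected
finite \'etale cover which trivializes $\mathcal L$, and let $\nu:X'\to\bar S$
be the normalization of $\bar S$ in the function field of $S'$. Since all leaves
have even dimension, $X'-S'$ has codimension at least $2$. The symplectic form
of $S'$ therefore extends to a symplectic form on $X'_{\reg}$. By Theorem
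\ref{leaves}, it is regular on any resolution of $X'$ which dominates a
resolution of $\bar S$. Thus $X'$ is a symplectic variety. As $\nu$ is finite,
$\IC(\bar S,\mathcal L)$ is a summand of $\nu_*\IC_{X'}\otimes\C$. The claim now
follows from Theorem \ref{local}, because $\dim X'$ is even.
\end{proof}

Let us call a symplectic variety {\em conical} if it is affine, and has a
$\C^\times$-action which contracts it to a point and for which $\sigma$ is
homogeneous.

\begin{cor}\label{semi}
Let $X$ be a conical symplectic variety. Then every perverse sheaf of complex
vector spaces on $X$ whose cohomology sheaves are locally constant along the
leaves is a direct sum of simple ones.
\end{cor}

\begin{proof}
Let $S$ be a leaf, and let $N$ be the normalization of its closure. Then $N$ is
a cone, and has canonical singularities because it is symplectic \cite{bea}. By
Braun's theorem \cite{bra}, the smooth locus of a klt germ has finite
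fundamental group. Thus $\pi_1(N_{\reg})$ is finite. Since $N_{\reg}-S$ has
codimension at least $2$, the group $\pi_1(S)$ is finite as well.

Hamiltonian flows trivialize the decomposition into leaves locally along each
leaf. The simple objects of our category are therefore the
$\IC(\bar S,\mathcal L)$ with $\mathcal L$ irreducible, and their $*$- and
$!$-restrictions to any leaf have locally constant cohomology. It suffices to
show that $\mathrm{Hom}(P,P'[1])=0$ for any two such objects
$P=\IC(\bar S,\mathcal L)$ and $P'=\IC(\bar S',\mathcal L')$. By d\'evissage, it
is enough to show that
\[
\mathrm{Hom}(i_T^*P,\ i_T^!P'[1])=0
\]
for each leaf $i_T:T\to X$. Now $i_T^*P$ lies in degrees $\le-\dim T$, and the
inequality is strict if $T\ne S$. By Corollary \ref{twist}, it then lies in
degrees $\le-\dim T-2$. Dually, $i_T^!P'$ lies in degrees $\ge-\dim T$, and in
degrees $\ge-\dim T+2$ if $T\ne S'$. The group in question thus vanishes unless
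$T=S=S'$. In that case it equals $H^1(S,\mathcal L^*\otimes\mathcal L')$, which
vanishes because $\pi_1(S)$ is finite.
\end{proof}

\section{Compact Varieties and Lefschetz Algebras}\label{cpt}

The definition of a symplectic variety makes equally good sense for complex
spaces, and we now allow these.

\begin{defn}\label{prim}
A compact K\"ahler symplectic variety $(X,\sigma)$ of positive dimension is
called {\em primitive} if $H^1(X,\cO)=0$ and
$H^0(X_{\reg},\Omega^2)=\C\sigma$.
\end{defn}

We will need the following results of Bakker and Lehn \cite{bl}. The topological
triviality of locally trivial families is proved in \cite{av}.

\begin{thm}[Bakker/Lehn]\label{tor}
Let $X$ be a primitive symplectic variety. Then $H^2(X,\Q)$ is a pure Hodge
structure whose $(2,0)$-part is spanned by a class $\sigma$, which pulls back to
the class of $\tilde\sigma$ on any resolution. It carries a symmetric bilinear
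form $q$ of signature $(3,b_2-3)$, with $q(\sigma,\sigma)=0$ and
$q(\sigma,\bar\sigma)>0$. Moreover, $X$ has a topologically trivial deformation
$\{X_t\}$ over a smooth base, such that
\begin{description}
\item[(i)] each $X_t$ is a primitive symplectic variety, with the same form $q$;
\item[(ii)] the period map $t\mapsto[\sigma_t]$ is a local isomorphism onto the
quadric $q=0$ in $\mathbb P(H^2(X,\C))$; and
\item[(iii)] the set of $t$ for which $X_t$ is projective is dense.
\end{description}
\end{thm}

Let $\dim X=2n$, and put $V=H^2(X,\R)$. For $\alpha\in V_\C$, let $L_\alpha$
denote cup product with $\alpha$ on $IH^*(X,\C)$, and let $H$ act on $IH^k$ as
multiplication by $k-2n$. We call $\alpha$ a {\em Lefschetz class} if
$L_\alpha^k:IH^{2n-k}\to IH^{2n+k}$ is bijective for all $k\geq 0$.
Equivalently, there is an operator $\Lambda_\alpha$ of degree $-2$, necessarily
unique, with $[L_\alpha,\Lambda_\alpha]=H$. We call
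$(L_\alpha,H,\Lambda_\alpha)$ the {\em Lefschetz $\mathfrak{sl}_2$-triple} of
$\alpha$. Lefschetz classes form a Zariski open subset of $V_\C$, on which
$\Lambda_\alpha$ is a regular function of $\alpha$. All of this depends only on
the topological space $X$.

The passage from Theorem \ref{lef} to Theorem \ref{llv} by varying the period
point follows the strategy of \cite{ll,ver}, as adapted to singular varieties in
\cite{tig}.

\setcounter{main}{3}
\begin{main}
Let $X$ be a primitive symplectic variety. Then the Lefschetz
$\mathfrak{sl}_2$-triples of classes in $H^2(X,\R)$ generate a Lie algebra $\g$
of endomorphisms of $IH^*(X,\R)$ isomorphic to $\so(4,b_2(X)-2)$.
\end{main}

\begin{proof}
Suppose first that $X$ is projective, and scale $\sigma$ so that
$q(\sigma,\bar\sigma)=1$. The maps $IH^*(X)\to H^*(\tilde X)\to IH^*(X)$ coming
from Theorem \ref{saito}(i) are morphisms of Hodge structures and of
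$H^*(X)$-modules. Hence $L_\sigma$ has bidegree $(2,0)$, and the map induced by
$\lambda_p$ on cohomology is $L_\sigma^{n-p}$. Let $H_1$ and $H_2$ act on
$IH^{r,s}$ by $r-n$ and $s-n$ respectively, so that $H=H_1+H_2$. By Theorem
\ref{lef} and complex conjugation, there are $\mathfrak{sl}_2$-triples
\[
(L_\sigma,H_1,N_1)\qquad\mbox{and}\qquad(L_{\bar\sigma},H_2,N_2).
\]
An endomorphism which commutes with the first two members of an
$\mathfrak{sl}_2$-triple is a highest weight vector of weight zero, and so
commutes with the third. Thus $L_{\bar\sigma}$ and $H_2$ commute with the whole
first triple. By the same principle, the first triple then commutes with $N_2$.
So the two triples commute with each other.

If $\alpha=a\sigma+b\bar\sigma$ with $ab\ne0$, it follows that $\alpha$ is a
Lefschetz class, with $\Lambda_\alpha=a^{-1}N_1+b^{-1}N_2$. For any Lefschetz
class, set
\[
K_\alpha=\tfrac12q(\alpha,\alpha)\Lambda_\alpha .
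\]
On the plane spanned by $\sigma$ and $\bar\sigma$ we then have
$K_\alpha=bN_1+aN_2$, which is linear in $\alpha$. If
$\beta=a'\sigma+b'\bar\sigma$, then $[L_\alpha,K_\beta]=ab'H_1+ba'H_2$ and
$q(\alpha,\beta)=ab'+ba'$. For general $\alpha$ and $\beta$ in this plane, we
therefore have
\begin{equation}\label{rel}
\begin{aligned}
K_{\alpha+\beta}&=K_\alpha+K_\beta,\qquad [K_\alpha,K_\beta]=0,\\
[[L_\alpha,K_\beta],L_\alpha]&=2q(\alpha,\beta)L_\alpha-q(\alpha,\alpha)L_\beta,\\
[[L_\alpha,K_\beta],K_\beta]&=-2q(\alpha,\beta)K_\beta+q(\beta,\beta)K_\alpha .
\end{aligned}
\end{equation}

Now let $X$ be arbitrary, and apply the above to the projective fibers $X_t$ of
Theorem \ref{tor}. The real planes spanned by $\mathrm{Re}\,\sigma_t$ and
$\mathrm{Im}\,\sigma_t$ are dense in an open subset of the Grassmannian of
$2$-planes in $V$. Thus (\ref{rel}) holds for a Zariski dense set of pairs
$(\alpha,\beta)\in V_\C\times V_\C$, and hence holds identically. In particular,
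the rational map $\alpha\mapsto K_\alpha$ is additive, and so extends to a linear
map on $V_\C$. This map is real on $V$.

Put $D_{\alpha\beta}=[L_\alpha,K_\beta]$, and define
$A_{\alpha\beta}\in\so(V)$ by
\[
A_{\alpha\beta}\gamma=q(\beta,\gamma)\alpha-q(\alpha,\gamma)\beta .
\]
Since the $L$'s commute, $[D_{\alpha\beta},L_\gamma]$ is symmetric in $\alpha$
and $\gamma$. Since the $K$'s commute, $[D_{\alpha\beta},K_\gamma]$ is symmetric
in $\beta$ and $\gamma$. Polarizing (\ref{rel}) therefore gives
\begin{equation}\label{conf}
[D_{\alpha\beta},L_\gamma]=q(\alpha,\beta)L_\gamma+L_{A_{\alpha\beta}\gamma},
\qquad
[D_{\alpha\beta},K_\gamma]=-q(\alpha,\beta)K_\gamma+K_{A_{\alpha\beta}\gamma}.
\end{equation}
The kernels of $\alpha\mapsto L_\alpha$ and $\alpha\mapsto K_\alpha$ are thus
proper $\so(V)$-invariant subspaces of $V$. As $\dim V\ge3$, they are zero. It
follows that a Lefschetz class has $q(\alpha,\alpha)\neq0$, so that
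$\Lambda_\alpha$ is a multiple of $K_\alpha$. Conversely, the identity
$[L_\alpha,K_\alpha]=\frac12q(\alpha,\alpha)H$ shows that every class with
$q(\alpha,\alpha)\ne0$ is a Lefschetz class.

Let $\g_0$ be the real span of the $D_{\alpha\beta}$ with $\alpha,\beta\in V$. By
(\ref{conf}) and the Jacobi identity,
\[
\g=L(V)\oplus\g_0\oplus K(V).
\]
Moreover, (\ref{conf}) defines a surjection $\g_0\to\R\oplus\so(V)$, sending
$D_{\alpha\beta}$ to $(q(\alpha,\beta),A_{\alpha\beta})$, whose kernel
$\mathfrak z$ is central in $\g$. The brackets on
\[
\g/\mathfrak z=V\oplus(\R\oplus\so(V))\oplus V
\]
are exactly those of the conformal algebra of $(V,q)$, which is
$\so(4,b_2-2)$. Finally, $\g=[\g,\g]$, because $H\in\g_0$ acts invertibly on
$L(V)$ and $K(V)$. A central extension of a semisimple Lie algebra splits, and so
this forces $\mathfrak z=0$.
\end{proof}

In particular, $\so(V)$ acts on each $IH^k(X,\R)$. A positive $3$-plane in $V$
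thus gives an action of $Sp(1)$, which plays the part of the action of the unit
quaternions on the harmonic forms of a hyper-K\"ahler manifold. The following
consequence is well known in the smooth case \cite{fuj}.

\begin{cor}\label{four}
If $X$ is a primitive symplectic variety and $k$ is odd, then $\dim IH^k(X)$ is
divisible by $4$.
\end{cor}

\begin{proof}
By Theorem \ref{tor}, we may assume that $X$ is projective. Choose a positive
$3$-plane $W\subset V$ containing the real and imaginary parts of $\sigma$. The
element $H_1-H_2=D_{\sigma\bar\sigma}-D_{\bar\sigma\sigma}$ lies in
$\so(W)\otimes\C$, and acts on $W_\C$ with eigenvalues $2,0,-2$. It acts on
$IH^{r,s}$ by $r-s$, and so has only odd eigenvalues on $IH^k$. Every
irreducible summand of the real $Sp(1)$-module $IH^k(X,\R)$ is therefore the
real form underlying some $S^{2j-1}\C^2$, and has real dimension $4j$.
\end{proof}

Our last application concerns a surjective morphism $f:X\to B$ of projective
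varieties. Its {\em perverse numbers} are
\[
{}^{\mathfrak p}h^{i,j}(f)=\dim H^{j-n}(B,P_i),\qquad\mbox{where }\
P_i={}^{\mathfrak p}\cH^{i-n}(Rf_*\IC_X).
\]
The next result is due to Shen and Yin \cite{sy} when $X$ is smooth. It was
extended in \cite{fsy} to varieties with a symplectic resolution, and in
\cite{tig} to isolated singularities. Given Theorem \ref{llv}, the idea of their
proofs applies in general.

\begin{cor}\label{pw}
Let $X$ be a projective primitive symplectic variety, and let $f:X\to B$ be a
surjective morphism to a projective variety with $0<\dim B<\dim X$; for example,
a Lagrangian fibration. Then
\[
{}^{\mathfrak p}h^{i,j}(f)=\dim IH^{i,j}(X)\qquad\mbox{for all } i,j.
\]
\end{cor}

\begin{proof}
Let $\beta\in V$ be the pull-back of an ample class on $B$. Then $\beta\ne0$ and
$\beta^{2n}=0$. Thus $\beta$ is not a Lefschetz class, and so
$q(\beta,\beta)=0$. The group $\mathrm{Spin}(V_\C)$ acts on $IH^*(X,\C)$
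preserving degrees, and satisfies $gL_\alpha g^{-1}=L_{g\alpha}$. Since it is
transitive on non-zero null vectors, $L_\beta$ and $L_\sigma$ are conjugate by a
degree-preserving automorphism.

Any operator of degree $2$ decomposes $IH^*(X,\C)$ into homogeneous Jordan
strings, and the number of strings occupying a given range of degrees is
invariant under such a conjugation. By the decomposition theorem,
\[
IH^k(X)\cong\bigoplus_{i+j=k}H^{j-n}(B,P_i)
\]
compatibly with $L_\beta$. By the hard Lefschetz theorem for the pure Hodge
module $P_i$ \cite{sai}, the strings of $L_\beta$ in the $i$th summand are all
centered in degree $n+i$. Hence ${}^{\mathfrak p}h^{i,j}(f)$ is the number of
strings of $L_\beta$ which are centered in degree $n+i$ and pass through degree
$i+j$. By Theorem \ref{lef}, the strings of $L_\sigma$ in
$\bigoplus_jIH^{j,i}(X)$ are likewise all centered in degree $n+i$. The
corresponding number for $L_\sigma$ is therefore
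$\dim IH^{j,i}(X)=\dim IH^{i,j}(X)$.
\end{proof}

\end{document}
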